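\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition*}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{Sharp $L^2$ estimates for distances and intersection patterns\\ over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and let $d$ be even. We prove the optimal bound, up to logarithmic factors, for the finite field Mattila integral of an arbitrary set in $\F_p^d$. This is the Fourier sum on which the intersection theorems of Pham and Yoo depend. The recent solution of the Erd\H{o}s--Falconer conjecture over prime fields shows that large sets determine a positive proportion of the distances. Our estimate shows that the distances are equidistributed, and gives the true order of the error. For $A,B\subset\F_p^d$ with $|A|,|B|\ge p^{d/2}$, the consequences include the following, again up to logarithmic factors.
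\begin{enumerate}
\item If $\nu(t)$ counts the pairs in $A\times B$ at distance $t$, then
\[\sum_{t\ne0}\Big(\nu(t)-\frac{|A||B|}{p}\Big)^2\lesssim p^{\frac d2-1}(|A||B|)^{3/2}.\]
\item If $d\equiv2\bmod4$ and $p\equiv3\bmod4$, then $|A\cap(gB+z)|$, whose mean over all rigid motions is $\mu=|A||B|/p^d$, has variance $\lesssim\mu^{3/2}$.
\end{enumerate}
Both bounds are sharp. We also obtain a fourth moment estimate for double character sums over arbitrary sets. The proof uses two polynomial arguments, one for small deviations from the mean and one for large deviations.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Mattila \cite{Mat} observed that two problems about a measure in $\mathbb{R}^d$ are governed by the square integral of the spherical averages of its Fourier transform. One is the size of the distance set of its support. The other is the size of the intersections of the support with its images under rigid motions. Iosevich and Rudnev \cite{IR} brought this quantity to the distance problem over finite fields, and Pham and Yoo \cite{PY} made it the basis of their study of intersection patterns.

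In odd dimensions, Fourier analysis already gives the correct exponents \cite{HIKR,PY}. In even dimensions it does not. Pham, Shen, Tran, and Xue \cite{PSTX} recently proved the Erd\H{o}s--Falconer conjecture over prime fields: if $d$ is even, then any $p^{d/2}\log(2p)$ points in $\F_p^d$ determine a positive proportion of all distances. Their theorem identifies the size at which many distances appear. It does not determine the Mattila integral of a larger set, which measures how evenly the distances and the intersections are distributed. That is the subject of this paper.

\subsection{The finite field setting and main questions}
Throughout, $p$ is an odd prime and $d=2h$ is even. We fix a nondegenerate symmetric bilinear form $x\cdot y$ on $\F_p^d$, put $\|x\|=x\cdot x$, and write $O(d)$ for its orthogonal group. The form is \emph{split} if it vanishes on a subspace of dimension $h$. The standard form $x_1^2+\dots+x_d^2$ is non-split exactly when $d\equiv2\bmod4$ and $p\equiv3\bmod4$.

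Let $\chi(t)=e^{2\pi it/p}$. For $f\colon\F_p^d\to\mathbb{C}$, define
\[\widehat f(\xi)=\sum_xf(x)\chi(-\xi\cdot x),\qquad \sigma_f(r)=\sum_{\|\xi\|=r}|\widehat f(\xi)|^2,\qquad \M(f)=\sum_{r\ne0}\sigma_f(r)^2.\]
Sets are identified with their indicator functions, and we call $\M(A)$ the \emph{Mattila sum} of $A$. Our Fourier transform is $p^d$ times the one in \cite{PY}.

\begin{question}
How large can $\M(A)$ be for a set $A\subset\F_p^d$ of given size?
\end{question}

\begin{question}
How close are the quantities
\[\nu_{A,B}(t)=\#\{(x,y)\in A\times B\colon\|x-y\|=t\}\qquad\text{and}\qquad|A\cap(gB+z)|\]
to their mean values $|A||B|/p$ and $|A||B|/p^d$?
\end{question}

Plancherel's theorem gives $\M(A)\le p^{2d}|A|^2$, and the spherical average estimate in \cite{KS} gives
\begin{equation}\label{eq:old}
\M(A)\ll p^{2d-1}|A|^2+p^{\frac{3d-1}{2}}|A|^3.
\end{equation}
More is known in the plane. Suppose that $p\equiv 3\bmod 4$, that the form is standard, and that $|A|\ge p$. The error in the formula $\sum_t\nu_{A,A}(t)^2\approx|A|^4/p$ is then $O(p|A|^{5/2})$ by the work of Chapman, Erdo\u{g}an, Hart, Iosevich, and Koh \cite{CEHIK}. For $|A|\le p^{4/3}$, it is $O(p^{2/3}|A|^{8/3}+p^{1/4}|A|^3)$ by the work of Murphy, Petridis, Pham, Rudnev, and Stevens \cite{MPPRS}. These are the estimates used in \cite{PY}.

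\noindent\textbf{Notation.} The relation $X\ll Y$ means $X\le CY$ with $C$ depending at most on $d$, and $X\sim Y$ means $X\ll Y\ll X$. The relation $X\lesssim Y$ means $X\ll Y(\log p)^C$ with $C$ absolute. The value $C=14$ is admissible everywhere, and we have not tried to lower it.

\subsection{Main results}
Our main theorem saves a factor $p^{1/2}$ in the second term of \eqref{eq:old}.

\begin{theorem}\label{thm:main}
Let $d$ be even. For every $A\subset\F_p^d$,
\[\M(A)\lesssim p^{2d-1}|A|^2+p^{\frac{3d}{2}-1}|A|^3.\]
\end{theorem}

The first term is the size of $\M(A)$ for a random set. The second term dominates when $|A|\ge p^{d/2}$, and it meets the Plancherel bound at $|A|=p^{d/2+1}$. It is attained throughout the range between these two sizes, and at least one logarithm is necessary (Proposition \ref{prop:sharp}).

The first consequence concerns distances.

\begin{theorem}\label{thm:dist}
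Let $d$ be even, and let $A,B\subset\F_p^d$ satisfy $|A|,|B|\ge p^{d/2}$. Then
\[\sum_{t\ne0}\Big(\nu_{A,B}(t)-\frac{|A||B|}{p}\Big)^2\lesssim p^{\frac d2-1}(|A||B|)^{3/2}.\]
In particular, the number of nonzero elements of $\F_p$ that are not distances between $A$ and $B$ is $\lesssim p^{\frac d2+1}(|A||B|)^{-1/2}$.
\end{theorem}

For $d=2$ and $A=B$, the right side is $|A|^3$. So the Guth--Katz bound \cite{GK} for the distance energy survives for sets of every size above $p$, once the expected value has been subtracted. The field has to be prime: for $A=B=\F_p^2$ inside $\F_{p^2}^2$, the corresponding sum has order $|A|^{7/2}$.

The second consequence concerns intersection patterns. For $P\subset\F_p^d\times\F_p^d$ and a set $R\subset O(d)\times\F_p^d$ of rigid motions, let $I(P,R)$ count the $(x,y)\in P$ and $(g,z)\in R$ with $x=gy+z$.

\begin{theorem}\label{thm:int}
Let $d$ be even and let the form be non-split. Let $A,B\subset\F_p^d$ satisfy $|A|,|B|\ge p^{d/2}$, and put $P=A\times B$ and $\mu=|P|/p^d$.
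\begin{enumerate}
\item[\textup{(1)}] We have
\[\frac{1}{p^d|O(d)|}\sum_{g\in O(d)}\sum_{z\in\F_p^d}\big(|A\cap(gB+z)|-\mu\big)^2\lesssim\mu^{3/2}.\]
\item[\textup{(2)}] For every set $R$ of rigid motions,
\[\Big|I(P,R)-\frac{|P||R|}{p^d}\Big|\lesssim p^{\frac{d^2-2d}{4}}|P|^{3/4}|R|^{1/2}.\]
\item[\textup{(3)}] Let $0<\varepsilon<1$. There is a set $E\subset O(d)$ with $|E|\lesssim\varepsilon^{-3}\mu^{-1/2}|O(d)|$ such that, for each $g\notin E$, at least $(1-\varepsilon)p^d$ shifts $z$ satisfy $\big||A\cap(gB+z)|-\mu\big|\le\varepsilon\mu$.
\end{enumerate}
\end{theorem}

In the plane, with $|A|=|B|=N$ and $\varepsilon$ fixed, part (3) gives $|E|\lesssim p^2/N$. This is optimal. The bounds in \cite{PY} are $p^3/N^{3/2}$ in general and $p^{9/4}/N$ for $p^{5/4}\le N\le p^{4/3}$.

Finally, applying the planar estimate to Cartesian products gives an analogue, for arbitrary sets, of the fourth moment bound of Ayyad, Cochrane, and Zheng \cite{ACZ} for intervals.

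\begin{corollary}\label{cor:char}
Let $X,Y\subset\F_p$ satisfy $|X|,|Y|\ge p^{1/2}$. Then
\[\sum_{\psi\ne1}\Big|\sum_{x\in X}\sum_{y\in Y}\psi(x+y)\Big|^4\lesssim p\,|X|^3|Y|^3,\]
where $\psi$ runs over the nontrivial multiplicative characters of $\F_p$.
\end{corollary}

These results do not improve the known thresholds for pinned distances, or for the appearance of every distance.

\subsection{Ideas of the proofs and relation to earlier work}
The main work is in the plane. Following Elekes and Sharir \cite{ES}, and Bennett, Iosevich, and Pakianathan \cite{BIP} over finite fields, we turn rigid motions into points of three-space and pairs of points of $A$ into lines. We must then show that the number of lines through a point has variance $\lesssim\mu^{3/2}$, where $\mu=|A|^2/p^2$ is its mean. The rich-point theorem of \cite{PSTX} treats fewer than $p^2/6$ lines. Larger families can be reached from it by random sampling, but this bounds the variance only by $\mu^2$, up to a logarithm. We need two further arguments.

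For \emph{small deviations}, we use the method of multiplicities from the finite field Kakeya problem \cite{Dvir,SS,DKSS}, with a different multiplicity at each point. It gives an $\ell^{3/2}$ estimate of the kind in \cite{EOT}. Our lines cross one special plane in a grid of side about $|A|$, which is much larger than $p$. As a result, the estimate holds with constant $1+O(p/|A|)$, and strict convexity turns it into a variance bound.

For \emph{large deviations}, we prove the Guth--Katz bound for points of richness at least $C\mu$, with no restriction on the number of lines. We interpolate in position and direction variables. This device is due to Lewko \cite{Lewko} (see also \cite{MX}), and it appears with two direction variables in \cite{PSTX}. What is new is a zero estimate that asks only for the degree in the position variables to be less than $p$. Its proof uses a chain of ideals, as in Philippon's zero estimates \cite{Phi}, to halve that degree repeatedly.

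The use of reflections and of a dyadic decomposition of isotropic fibres comes from \cite{PSTX}. The passage to higher dimensions is an averaged version of the extraction argument of Pham, Shen, and Xue \cite{PSX}. No incidence theorem is assumed.

\noindent\textbf{Organization of the paper.} Section 2 collects algebraic and Fourier lemmas. Section 3 proves the variance bound for regular sets in the plane. Section 4 deduces Theorem \ref{thm:main} and shows that it is sharp. Sections 5 and 6 contain the applications to distances and to intersections.

\section{Preliminaries: algebraic and Fourier lemmas}

\subsection{Multiplicities and degrees}
Polynomials and varieties are taken over an algebraic closure of $\F_p$. The first lemma is the multiplicity version of the Schwartz--Zippel lemma \cite{DKSS}.

\begin{lemma}\label{lem:SZ}
If $G(u,v)$ is a nonzero polynomial of degree at most $D$ and $|S_1|,|S_2|\le c$, then $\sum_{q\in S_1\times S_2}\mult_qG\le cD$.
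\end{lemma}
\begin{proof}
Let $G_e(u)v^e$ be the leading term of $G$ in $v$. For $\alpha\in S_1$, put $i=\mult_\alpha G_e$. The coefficient $H(v)$ of $(u-\alpha)^i$ in $G$ has degree $e$, and $\mult_{(\alpha,\beta)}G\le i+\mult_\beta H$. Summing over $\alpha$ and $\beta$ gives at most $c(D-e)+ce$.
\end{proof}

Give $\Aff^5$ the coordinates $(t,u,v,\alpha,\beta)$. Let $\Pi(j,m)$ be the space of polynomials of degree at most $j$ in $(t,u,v)$ and at most $m$ in $(\alpha,\beta)$. Its dimension is at least $(j+1)^3m^2/12$. For an irreducible $W\subset\Aff^5$ of dimension $\kappa$, let $d_i(W)$ be the intersection number of its closure in $\mathbb{P}^3\times\mathbb{P}^2$ with $\kappa-i$ hyperplanes from the first factor and $i$ hyperplanes from the second. If $W$ is a component of the zero set $Z(J)$ of an ideal $J$, let $\len_W(J)$ be the length of $\mathcal{O}_{\Aff^5,W}/J$.

\begin{lemma}\label{lem:bezout}
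Let $j,m\ge1$ and $1\le\kappa\le4$.
\begin{enumerate}
\item[\textup{(1)}] If $J$ is generated by elements of $\Pi(j,m)$, then
\[\sum_W\len_W(J)\,d_i(W)\ll j^{3-\kappa+i}m^{2-i},\]
where $W$ runs over the components of $Z(J)$ of dimension $\kappa$.
\item[\textup{(2)}] Vanishing on an irreducible variety $W$ of dimension $\kappa$ imposes $O\big(\sum_id_i(W)j^{\kappa-i}m^i\big)$ linear conditions on $\Pi(j,m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $5-\kappa$ general linear combinations of the generators. They form a regular sequence in the local ring of each $W$, so their intersection multiplicity along $W$ is at least $\len_W(J)$. Intersect the corresponding hypersurfaces of bidegree $(j,m)$ one at a time, discarding any component that lies in the next hypersurface. No discarded component contains a $W$, and discarding only lowers the numbers $d_i$. The claim follows from B\'ezout's theorem in $\mathbb{P}^3\times\mathbb{P}^2$ \cite{Ful}.

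(2) Under the embedding given by $\Pi(j,m)$, the closure of $W$ has degree $\Delta=\sum_i\binom{\kappa}{i}d_i(W)j^{\kappa-i}m^i$. An irreducible variety of dimension $\kappa$ and degree $\Delta$ spans a projective space of dimension less than $\Delta+\kappa$.
\end{proof}

\subsection{Fourier identities}
For $F\colon\F_p\to\mathbb{C}$, put $\Var(F)=\min_{c\in\mathbb{C}}\sum_{t\ne0}|F(t)-c|^2$. The following facts are standard. Part (3) is the zero-sphere estimate of \cite{IKLPS}.

\begin{lemma}\label{lem:fourier}
Let $A,B\subset\F_p^d$ with $d=2h$, and put $\tau(r)=\sum_{\|\xi\|=r}\widehat A(\xi)\overline{\widehat B(\xi)}$.
\begin{enumerate}
\item[\textup{(1)}] $\Var(\nu_{A,B})=p^{-d}\Var(\tau)\le p^{-d}\M(A)^{1/2}\M(B)^{1/2}$.
\item[\textup{(2)}] $\big|\nu_{A,B}(0)-|A||B|/p\big|\le p^h(|A||B|)^{1/2}$.
\item[\textup{(3)}] If the form is non-split, then $\sigma_A(0)\le p^{d-1}|A|+p^{h-1}|A|^2$.
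\end{enumerate}
\end{lemma}
\begin{proof}
Let $\epsilon=1$ if the form is split and $\epsilon=-1$ otherwise. For $s\ne0$, the Gauss sum $\sum_x\chi(s\|x\|+\xi\cdot x)$ equals $\epsilon p^h\chi(-\|\xi\|/4s)$. Hence
\begin{equation}\label{eq:gauss}
\sum_t\nu_{A,B}(t)\chi(st)=\epsilon p^{-h}\sum_r\tau(r)\chi(-r/4s)\qquad(s\ne0).
\end{equation}
Now $\Var(F)$ is the squared distance from $F$ to the span of $1$ and $\delta_0$. The Fourier transform on $\F_p$ preserves this span, so it multiplies $\Var$ by $p$. Since $s\mapsto-1/4s$ permutes $\F_p^*$, the identity in (1) follows from \eqref{eq:gauss}. The inequality follows from $|\tau|^2\le\sigma_A\sigma_B$.

By Plancherel's theorem, \eqref{eq:gauss} has modulus at most $p^h(|A||B|)^{1/2}$. Averaging over $s$ gives (2). For $A=B$ and $\epsilon=-1$, the same average gives
\[0\le p\,\nu_{A,A}(0)=|A|^2-p^{-h}\big(p\,\sigma_A(0)-p^d|A|\big),\]
which is (3).
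\end{proof}

\section{Points and rigid motions in the plane}\label{sec:plane}
Let $V$ be a nondegenerate quadratic space of dimension two over $\F_p$. In this section, $x_1,x_2$ denote \emph{null coordinates}, so that $\|x\|=x_1x_2$. There are two cases.
\begin{itemize}
\item If $V$ is split, then $(x_1,x_2)$ identifies $V$ with $\F_p^2$. We put $\Lambda=\F_p^*$.
\item Otherwise, $x_1$ identifies $V$ with $\F_{p^2}$, and $x_2=x_1^p$. We put $\Lambda=\{\lambda\in\F_{p^2}\colon\lambda^{p+1}=1\}$.
\end{itemize}
In both cases we regard $V$ as a subset of $\Aff^2$, and $|\Lambda|=p\pm1$. The reflections of $V$ are the maps $g_\lambda y=(\lambda y_2,\lambda^{-1}y_1)$ with $\lambda\in\Lambda$. We identify $\X=\Lambda\times V$ with the set of motions $y\mapsto g_\lambda y+z$. For $A\subset V$, put
\[\rho(\lambda,z)=|A\cap(g_\lambda A+z)|,\qquad n=|A|^2,\qquad\mu=n/p^2.\]
Thus $\mu$ is the mean of $\rho$ on $\X$.

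\begin{definition*}
Let $N<p^2$. A nonempty set $A\subset V$ is \emph{$N$-regular} if the following hold for some $a,c\ge1$ with $ac\le N$ and some $b\ge N^{1/2}$.
\begin{enumerate}
\item[\textup{(R1)}] The coordinate $x_1$ takes at most $c$ values on $A$, each at most $a$ times.
\item[\textup{(R2)}] Every curve of degree $e$ in $\Aff^2$ contains at most $be$ points of $A$.
\item[\textup{(R3)}] $A$ lies on a reduced curve $\Gamma$ of degree at most $\delta:=N/b$, and the equation $f$ of each irreducible component of $\Gamma$ satisfies $\deg_{x_2}f\ge\frac12\deg f$.
\end{enumerate}
\end{definition*}

These conditions imply $|A|\le N$, $\delta\le b$, and $\delta<p$. In Section 4 we reduce arbitrary sets to regular ones.

\begin{theorem}\label{thm:regular}
If $A$ is $N$-regular, then
\[\sum_{\gamma\in\X}(\rho(\gamma)-\mu)^2\ll(N^3+pN^2)\log^2p.\]
\end{theorem}

This is a combination of the next two results.

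\begin{proposition}[Small deviations]\label{prop:small}
If $A$ is $N$-regular, then
\[\Big(\sum_{\gamma\in\X}\rho(\gamma)^{3/2}\Big)^{2/3}\le n+|\Lambda|N.\]
\end{proposition}

\begin{proposition}[Large deviations]\label{prop:large}
There is an absolute constant $C_0\ge1$ such that, if $A$ is $N$-regular and $k\ge\max\{1,C_0\mu\}$, then
\[\#\{\gamma\in\X\colon\rho(\gamma)\ge k\}\ll\frac{N^3\log p+pN^2}{k^2}.\]
\end{proposition}

For the rest of the section, $A$ is a fixed $N$-regular set.

\subsection{Lines in three-space}
Embed $\X$ in $\Aff^3$ by $(\lambda,z)\mapsto(\lambda,z_1,\lambda z_2)$. The motions that send $y$ to $x$ are exactly the $|\Lambda|$ points of $\X$ on the line
\[\ell_{xy}=\{(t,\ x_1-ty_2,\ tx_2-y_1)\colon t\in\Aff^1\}.\]
Let $\mathcal{L}$ be the set of the $n$ distinct lines $\ell_{xy}$ with $x,y\in A$. Then $\rho(\gamma)$ is the number of lines of $\mathcal{L}$ through $\gamma$. For a nonzero polynomial $F$, let $\ord_\ell F$ be the largest $s$ such that $F$ lies in the $s$-th power of the ideal of $\ell$.

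\begin{lemma}\label{lem:grid}
If $F(t,u,v)$ is nonzero of degree at most $D$, then $\sum_{\ell\in\mathcal{L}}\ord_\ell F\le ND$.
\end{lemma}
\begin{proof}
Dividing $F$ by a power of $t$ changes none of the orders, so we may assume that $F(0,u,v)\ne0$. The lines meet the plane $t=0$ at the points $q=(0,x_1,-y_1)$. By (R1), these form a grid with sides at most $c$. Since $\mult_qF$ is at most the multiplicity of $F(0,u,v)$ at $q$, Lemma \ref{lem:SZ} gives $\sum_q\mult_qF\le cD$.

Fix $q$ and move it to the origin. Let $H$ be the lowest homogeneous part of $F$, which has degree $\mult_qF$. The ideal of a line $\ell=\ell_{xy}$ through $q$ is homogeneous, so $\ord_\ell F\le\ord_\ell H$. The latter is at most the multiplicity of the nonzero polynomial $H(1,u,v)$ at $(-y_2,x_2)$. For the lines through $q$, these points form a grid with sides at most $a$. By Lemma \ref{lem:SZ} again, the orders along these lines sum to at most $a\mult_qF$. The total is at most $acD\le ND$.
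\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}
Let $w\colon\X\to\mathbb{Z}_{\ge0}$ be nonzero, let $\|w\|_3=(\sum_\gamma w(\gamma)^3)^{1/3}$, and let $M$ be an integer tending to infinity. Multiplicity $Mw(\gamma)$ at $\gamma$ imposes $\binom{Mw(\gamma)+2}{3}$ linear conditions. So there is a nonzero polynomial $F$, of degree at most $D=(1+o(1))M\|w\|_3$, with $\mult_\gamma F\ge Mw(\gamma)$ for every $\gamma\in\X$.

Fix $\ell\in\mathcal{L}$ and put $s=\ord_\ell F$. Choose affine coordinates $(t,u',v')$ in which $\ell$ is the $t$-axis, and write $F=\sum F_{ij}(t)u'^iv'^j$. Some $F_{ij}$ with $i+j=s$ is nonzero. It vanishes to order at least $Mw(\gamma)-s$ at each $\gamma\in\ell\cap\X$. Therefore
\[M\sum_{\gamma\in\ell\cap\X}w(\gamma)\le D+|\Lambda|\ord_\ell F.\]
Sum over $\ell$, apply Lemma \ref{lem:grid}, divide by $M$, and let $M\to\infty$. We obtain
\[\sum_\gamma w(\gamma)\rho(\gamma)\le(n+|\Lambda|N)\|w\|_3.\]
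By homogeneity and continuity, this holds for all real $w\ge0$. Taking $w=\rho^{1/2}$ proves the proposition. \qed

\subsection{A zero estimate}
The map
\[(t,x,y)\longmapsto(t,u,v,\alpha,\beta)=(t,\ x_1-ty_2,\ tx_2-y_1,\ -y_2,\ x_2)\]
is an isomorphism $\Aff^1\times\Aff^4\to\Aff^5$, and we use both sets of coordinates. The image of $\Aff^1\times\{(x,y)\}$ is the \emph{lift} of $\ell_{xy}$. It records a point of the line together with its direction. The derivation
\[\D=\partial_t+\alpha\partial_u+\beta\partial_v\]
maps $\Pi(j,m)$ to $\Pi(j,m+1)$. In the coordinates $(t,x,y)$, it is differentiation in $t$.

We first count the points of $A\times A$ on subvarieties of $\Aff^4$.

\begin{lemma}\label{lem:count}
Let $Y\subset\Aff^4$ be irreducible of degree $e$. Then $|Y\cap(A\times A)|$ is at most
\begin{enumerate}
\item[\textup{(1)}] $2be$, if $Y$ is a curve;
\item[\textup{(2)}] $2Ne$, if $Y$ is a surface that is not a product of two components of $\Gamma$;
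\item[\textup{(3)}] $2bNe$, if $Y$ is a hypersurface.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that the projection of $Y$ to the $x$-plane is nonconstant. Let $C$ be the closure of its image, and let $e'=\deg C$. The projection has degree at most $e/e'$, so at most $(e/e')\mult_xC$ points of $Y$ lie over a point $x$. It suffices to show that $\sum_{x\in A}\mult_xC\le2be'$. If $C\not\subset\Gamma$, B\'ezout's theorem bounds this sum by $\delta e'\le be'$. If $C\subset\Gamma$, then $e'\le\delta\le b$. The genus formula gives $\sum_{x\in C}(\mult_xC-1)\le e'^2\le be'$, and (R2) gives $|A\cap C|\le be'$.

(2) The surface is not contained in $\Gamma\times\Gamma$, so we may assume that it is not contained in $\Gamma\times\Aff^2$. It meets this hypersurface in curves of total degree at most $\delta e$. Now apply (1) and use $b\delta=N$.

(3) Let $f(x,y)$ be the equation of $Y$. By (R2), at most $be$ points $x\in A$ make $f(x,\cdot)$ identically zero. For every other $x$, there are at most $be$ zeros $y\in A$.
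\end{proof}

\begin{lemma}[Zero estimate]\label{lem:zero}
There is an absolute constant $S\in\mathbb{N}$ such that the following holds when $p>S$. If $j<p$, $m\ge4S$, and $Q\in\Pi(j,m)$ is nonzero, then the number of lines of $\mathcal{L}$ on whose lifts $Q$ vanishes identically is
\[\ll(j^2m^2+jmN+mbN)\log p.\]
\end{lemma}
\begin{proof}
We may assume that $mb\le N$, since otherwise the bound exceeds $n$. If $j\le m$, expand $Q$ in powers of $t$ in the coordinates $(t,x,y)$. A nonzero coefficient has degree at most $2m$ and vanishes at every pair being counted. Lemma \ref{lem:count}(3) then gives the bound $4mbN$.

Now let $j>m$. We show that all but $O(j^2m^2+jmN+mbN)$ of the lifts in $Z(Q)$ lie in the zero set of a nonzero element of $\Pi(\lfloor j/2\rfloor,m)$. Repeating this step $O(\log p)$ times proves the lemma.

For $0\le i\le4$, let $J_i$ be the ideal generated by the polynomials $\D^sQ$ with $0\le s\le iS$. All these generators lie in $\Pi(j,2m)$. A lift contained in $Z(Q)$ is contained in $Z(J_4)$. So it lies in a chain $W_4\subset W_3\subset\dots\subset W_0$, where $W_i$ is an irreducible component of $Z(J_i)$. The five dimensions lie between $1$ and $4$, so two consecutive members coincide. Thus every such lift lies in a positive-dimensional variety $W$ that is a component of both $Z(J_i)$ and $Z(J_{i+1})$, for some $i\le3$. We call $W$ \emph{invariant} if $\D$ preserves its ideal $I(W)$.

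\textbf{Case 1: components that are not invariant.} Choose $G\in I(W)$ with $\D G\notin I(W)$. Let $\mathfrak m$ be the maximal ideal of $\mathcal{O}_{\Aff^5,W}$, and put
\[\mathfrak a_e=\{F\in\mathcal{O}_{\Aff^5,W}\colon\D^sF\in\mathfrak m\text{ for }0\le s\le e\}.\]
These are ideals by the Leibniz rule, and $J_i\subset\mathfrak a_S$ because $W\subset Z(J_{i+1})$. For $1\le e\le S<p$, we have $G^e\in\mathfrak a_{e-1}$, while $\D^e(G^e)\equiv e!\,(\D G)^e\not\equiv0$ modulo $\mathfrak m$. So the chain $\mathfrak a_0\supset\dots\supset\mathfrak a_S$ is strict, and $\len_W(J_i)>S$.

By the two parts of Lemma \ref{lem:bezout}, vanishing on all these components together imposes $O(j^3m^2/S)$ conditions on $\Pi(j,m)$. The implied constant does not depend on $S$. For $S$ large enough, this number is less than $\dim\Pi(\lfloor j/2\rfloor,m)$. Hence a nonzero element of that space vanishes on all of them.

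\textbf{Case 2: invariant components.} Here every $\D^sQ$ vanishes on $W$. In the coordinates $(t,x,y)$, the degree of $Q$ in $t$ is at most $j<p$. By Taylor's formula, $Q$ and all its $t$-derivatives vanish on the whole $t$-line through any point of $W$. Since $W$ is a component, $W=\Aff^1\times Y$ for an irreducible $Y\subset\Aff^4$. We count the points of $A\times A$ on these varieties $Y$, one dimension at a time.

\emph{Points.} Each gives $d_0(W)\ge1$. By Lemma \ref{lem:bezout}(1), there are $O(j^2m^2)$ of them.

\emph{Curves.} Consider
\[\phi=u+\theta v=x_1-ty_2+\theta tx_2-\theta y_1,\]
where $\theta$ is a general constant. The monomials $1,t,\theta t,\theta$ are linearly independent. So, for general $t$, the linear form $\phi$ on $\Aff^4$ does not vanish identically on any component of the locus at infinity of $Y$. If $Y$ is a curve, it follows that the map $(t,\phi)\colon W\to\Aff^2$ has degree $\deg Y$. Hence $\de Y\le d_0(W)$, and the sum of these degrees is $O(jm^2)$. By Lemma \ref{lem:count}(1), the curves contribute $O(jm^2b)=O(jmN)$.

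\emph{Surfaces.} Take $\phi$ as above, and let $\phi'$ be a general linear form in $u,v,\alpha,\beta$. For general $t$, the forms $\phi$ and $\phi'$ have no common zero on the locus at infinity of $Y$. So $(t,\phi,\phi')\colon W\to\Aff^3$ has degree $\deg Y$, and $\deg Y\le d_0(W)+d_1(W)$. The sum of these degrees is $O(m^2+jm)=O(jm)$. By Lemma \ref{lem:count}(2), the surfaces that are not products of components of $\Gamma$ contribute $O(jmN)$.

Suppose instead that $Y=Z(f)\times Z(f')$ is such a product. Both curves have degree less than $p$, so their projections to the first coordinate are separable. A general point $(0,u,v)$ therefore has exactly $\deg_{x_2}f\cdot\deg_{x_2}f'$ preimages in $W$. The number of points in a finite fibre of $W\to\Aff^3$ is at most $d_0(W)$. By (R3), $\deg f\cdot\deg f'\le4d_0(W)$. By (R2) and Lemma \ref{lem:bezout}(1), these products contribute $O(m^2b^2)=O(mbN)$.

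\emph{Hypersurfaces.} The product $f$ of their equations divides $Q$. Regard $f$ as a polynomial in $\mathbf a=(x_1,-y_1)$ and $\mathbf b=(\alpha,\beta)$, so that $(u,v)=\mathbf a+t\mathbf b$. For fixed $(t,u,v)$, the degree of $f$ in $\mathbf b$ is at most $m$. In other words, $f$ has degree at most $m$ on every plane $\mathbf a+t\mathbf b=\mathbf z$. The same is then true on every plane $t'\mathbf a+\mathbf b=\mathbf z$ with $t'\ne0$. This is a closed condition on $t'$, so it also holds for $t'=0$. Thus $f$ has degree at most $m$ in each of $\mathbf a$ and $\mathbf b$, and $\deg f\le2m$. By Lemma \ref{lem:count}(3), the hypersurfaces contribute $O(mbN)$.

Adding the four contributions completes the step.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}
We may assume that $p>S$. Let $R=\{\gamma\in\X\colon\rho(\gamma)\ge k\}$. We may assume that $R$ is nonempty, so $k\le N$. In particular, a bound $|R|\ll n/k$ is sufficient.

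\textbf{Case 1: $k\ge14\delta^2$.} By (R3), no component of $\Gamma$ is a line $x_1=\text{const}$. Call a point of $A$ \emph{bad} if it is singular on $\Gamma$, or if it lies on a component other than a line $x_2=\text{const}$ and the tangent there is parallel to a coordinate axis. Since $\delta<p$, both partial derivatives of the equation of such a component are nonzero. By B\'ezout's theorem, there are at most $3\delta^2$ bad points. A point $x\in A$ that is not bad lies on a unique component $\Gamma_x$.

Fix $\gamma\in R$ and consider the pairs $(x,y)\in A\times A$ with $x=\gamma y$. At most $6\delta^2$ of them contain a bad point. By B\'ezout's theorem, at most $\delta^2$ of the others have $\Gamma_x\ne\gamma\Gamma_y$. So at least $k/2$ pairs contain no bad point and satisfy $\Gamma_x=\gamma\Gamma_y$.

For these pairs, neither $\Gamma_x$ nor $\Gamma_y$ is a line $x_2=\text{const}$, because $\gamma$ exchanges the two coordinate directions. So neither tangent is parallel to an axis. The requirement that $g_\lambda$ carry one tangent direction to the other then determines $\lambda^2$. Each pair therefore occurs for at most two motions $\gamma$, and $|R|\le4n/k$.

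\textbf{Case 2: $k<14\delta^2$.} Now $b\ll N/\sqrt k$. Put $s_*=k|R|/(4n)$. We may assume that $s_*\ge2$. Let $n_s$ be the number of lines of $\mathcal{L}$ that contain at least $s$ points of $R$. The lines with fewer than $2s_*$ points account for at most $k|R|/2$ incidences. Hence
\begin{equation}\label{eq:dyadic}
k|R|\ll\sum_ss\,n_s,
\end{equation}
where $s$ runs over the powers of two with $s_*\le s\le\min\{|R|,p+1\}$. We bound $n_s$ in two ranges.

\emph{The range $s^3\ge10^6|R|$.} Keep each point of $R$ independently with probability $\theta=10^3(|R|/s^3)^{1/2}\le1$. Then $\theta s\ge10^3$ and $\theta|R|=10^{-6}(\theta s)^3$. By the inequalities of Markov and Chebyshev, there is an outcome in which at most $10\theta|R|$ points are kept, and at least $n_s/2$ lines keep more than $\theta s/2$ points each.

Put $D=\lfloor\theta s/2\rfloor$. Since $\binom{D+3}{3}\ge(\theta s)^3/48>10\theta|R|$, a nonzero polynomial of degree at most $D$ vanishes at all the points kept. It vanishes on each of those lines. Lemma \ref{lem:grid} gives $n_s\ll N(|R|/s)^{1/2}$. Since $s\le p+1$, this range contributes $O(N(p|R|)^{1/2})$ to \eqref{eq:dyadic}.

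\emph{The range $s^3<10^6|R|$.} Put
\[C=4000S,\qquad m=\big\lceil C(|R|/s^3)^{1/2}\big\rceil,\qquad j=sm-1.\]
Then $4S\le m\le2C(|R|/s^3)^{1/2}$. If we take $C_0=17C^2$, then
\[j\le2C(|R|/s_*)^{1/2}=4C(n/k)^{1/2}<p.\]
This is the only use of the assumption $k\ge C_0\mu$.

We seek $Q\in\Pi(j,m)$ such that, for every $(t_0,u_0,v_0)\in R$,
\[Q(t_0+\zeta,\ u_0+\zeta\alpha,\ v_0+\zeta\beta,\ \alpha,\ \beta)\equiv0\pmod{\zeta^m}\]
identically in $\alpha$ and $\beta$. The coefficient of $\zeta^i$ has degree at most $m+i$ in $(\alpha,\beta)$, so each point imposes at most $3m^3$ linear conditions. Since
\[\dim\Pi(j,m)\ge s^3m^5/12>3m^3|R|,\]
there is a nonzero solution $Q$. On the lift of a line containing $s$ points of $R$, it restricts to a polynomial of degree at most $j$ with at least $sm>j$ zeros, counted with multiplicity. So it vanishes on that lift. Lemma \ref{lem:zero} gives
\[s\,n_s\ll\Big(\frac{|R|^2}{s^3}+\frac{N|R|}{s}+\frac{bN|R|^{1/2}}{s^{1/2}}\Big)\log p.\]

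Each term decreases geometrically in $s$, so the sum is bounded by its value at $s=s_*$. Using $n\le N^2$ and $b\ll N/\sqrt k$, we obtain from \eqref{eq:dyadic}
\[k|R|\ll\Big(\frac{N^6}{k^3|R|}+\frac{N^3}{k}\Big)\log p+N(p|R|)^{1/2}.\]
Whichever term on the right is largest, it follows that $k^2|R|\ll N^3\log p+pN^2$. \qed

\subsection{Proof of Theorem \ref{thm:regular}}
The motions with $\rho>C_0\mu$ fall into $O(\log p)$ dyadic classes. By Proposition \ref{prop:large}, they contribute $O((N^3+pN^2)\log^2p)$. Let $\Sigma$ be the contribution of the motions with $\rho\le C_0\mu$. If $n<pN$, then
\[\Sigma\ll p^3\mu^2=n^2/p<nN\le N^3.\]

Suppose that $n\ge pN$. Since $|\X|=p^2|\Lambda|$, Proposition \ref{prop:small} gives
\[\frac1{|\X|}\sum_\gamma\Big(\frac{\rho(\gamma)}{\mu}\Big)^{3/2}\le\frac{p}{|\Lambda|}\Big(1+\frac{|\Lambda|N}{n}\Big)^{3/2}=1+O\Big(\frac{pN}{n}\Big).\]
Here we used $1/p\le pN/n$, which follows from $n\le N^2\le p^2N$. The function
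\[\Phi(s)=s^{3/2}-1-\tfrac32(s-1)\]
is nonnegative for $s\ge0$, and $\Phi(s)\ge\frac38C_0^{-1/2}(s-1)^2$ for $0\le s\le C_0$. Since $\rho/\mu$ has mean $1$, the mean of $\Phi(\rho/\mu)$ is $O(pN/n)$. Therefore
\[\Sigma\ll\mu^2\cdot p^3\cdot\frac{pN}{n}=nN\le N^3,\]
as required. \qed

\section{The Mattila sum}
By Minkowski's inequality, $f\mapsto\M(f)^{1/4}$ is a seminorm. It is also invariant under isometries.

\subsection{Proof of Theorem \ref{thm:main} in two dimensions}

\begin{lemma}\label{lem:decomp}
Let $A\subset V$ be nonempty, and suppose that $N:=2|A|<p^2$. Then $A$ can be partitioned into $O(\log^2p)$ sets, each of which is $N$-regular or becomes $N$-regular under the reflection $g_1$.
\end{lemma}
\begin{proof}
Put $b_i=2^iN^{1/2}$. Start from the least $i\ge0$ with $b_i\ge|A|$, so that $A$ satisfies (R2) with $b=b_i$.

Suppose that the current set satisfies (R2) with $b=b_i$, where $i\ge1$. As long as some irreducible curve, of degree $e$ say, contains more than $b_ie/2$ of the remaining points, remove those points. The points removed at this stage form a set $A_i$. It satisfies (R2) with $b=b_i$, and it lies on a curve of degree at most $2|A|/b_i=N/b_i$. The remaining set satisfies (R2) with $b=b_{i-1}$, and we continue. By a dimension count, the final remainder $A_0$ lies on a curve of degree at most $N^{1/2}=N/b_0$.

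Every polynomial $f$ has $\deg_{x_2}f\ge\frac12\deg f$ or $\deg_{x_1}f\ge\frac12\deg f$. Divide each $A_i$ into two parts according to the type of a component through each point, and apply $g_1$, which exchanges $x_1$ and $x_2$, to the second part. Both parts now satisfy (R2) and (R3).

Finally, divide each part according to the dyadic size of the fibres of $x_1$. There are at most $2|A|/a$ fibres of size in $(a/2,a]$, which gives (R1).
\end{proof}

Let $A'$ be $N$-regular, with $\rho$ and $\mu$ as in Section \ref{sec:plane}. If $\|\xi\|=r\ne0$, then $\lambda\mapsto g_\lambda\xi$ is a bijection from $\Lambda$ onto the circle of radius $r$. Plancherel's theorem in $z$ gives
\[\sum_{\gamma\in\X}(\rho(\gamma)-\mu)^2=p^{-2}\sum_{\lambda\in\Lambda}\sum_{\xi\ne0}|\widehat{A'}(\xi)|^2|\widehat{A'}(g_\lambda\xi)|^2\ge p^{-2}\M(A').\]
Theorem \ref{thm:regular}, Lemma \ref{lem:decomp}, and the triangle inequality now show that
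\begin{equation}\label{eq:plane}
\M(A)\ll(p^3|A|^2+p^2|A|^3)\log^{10}p
\end{equation}
whenever $|A|<p^2/2$. For larger sets, \eqref{eq:plane} follows from $\M(A)\le p^4|A|^2$. \qed

\subsection{Proof of Theorem \ref{thm:main} in higher dimensions}
We first extend \eqref{eq:plane} to functions $f\colon V\to\{0,1,\dots,p^d\}$. Write $f=\sum_i2^i1_{A_i}$ in binary. There are $O(\log p)$ terms, and they satisfy $2^i|A_i|\le\|f\|_1$ and $4^i|A_i|\le\|f\|_2^2$, with norms taken in counting measure. The triangle inequality gives
\begin{equation}\label{eq:weighted}
\M(f)^{1/2}\lesssim p^{3/2}\|f\|_2^2+p\,\|f\|_1\|f\|_2.
\end{equation}

Now let $d=2h\ge4$. If $|A|>p^{h+1}$, the theorem follows from $\M(A)\le p^{2d}|A|^2$. So we assume that $|A|\le p^{h+1}$.

Let $U$ be a uniformly random totally isotropic subspace of dimension $h-1$. Then $V=U^\perp/U$ is a nondegenerate plane. By Witt's theorem, $O(d)$ is transitive on the nonzero vectors of each sphere. There are $\sim p^{d-1}$ such vectors. Of these, $O(p^h)$ lie in $U^\perp$, and the number is $\sim p^h$ when the radius is nonzero. Hence, for $\xi\ne0$,
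\begin{equation}\label{eq:prob}
\mathbb{P}(\xi\in U^\perp)\ll p^{1-h},\qquad\mathbb{P}(\xi\in U)\ll p^{-h}1_{\|\xi\|=0},
\end{equation}
and the first probability is $\sim p^{1-h}$ when $\|\xi\|\ne0$.

For each coset $K$ of $U^\perp$, translate $A\cap K$ into $U^\perp$ and project it to $V$. Let $f_K$ count the points in each fibre of this projection. Expanding the square and summing first over cosets of $U$, we find
\[\sum_{\xi\in U^\perp,\ \|\xi\|=r}|\widehat A(\xi)|^2=p^{h-1}\sum_K\sigma_{f_K}(r).\]
Averaging over $U$ gives $\sigma_A(r)\ll p^{d-2}\,\mathbb{E}\sum_K\sigma_{f_K}(r)$ for $r\ne0$. By Minkowski's inequality,
\begin{equation}\label{eq:reduce}
\M(A)^{1/2}\ll p^{d-2}\,\mathbb{E}\sum_K\M(f_K)^{1/2}.
\end{equation}

The sums $\sum_K\|f_K\|_1^2$ and $\sum_K\|f_K\|_2^2$ count the pairs in $A\times A$ whose difference lies in $U^\perp$ and in $U$, respectively. By \eqref{eq:prob} and Lemma \ref{lem:fourier}(2),
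\[\mathbb{E}\sum_K\|f_K\|_1^2\ll|A|+p^{1-h}|A|^2,\qquad\mathbb{E}\sum_K\|f_K\|_2^2\ll|A|+p^{-h}\nu_{A,A}(0)\ll|A|.\]
Insert \eqref{eq:weighted} into \eqref{eq:reduce} and apply the Cauchy--Schwarz inequality. This gives
\[\M(A)^{1/2}\lesssim p^{d-2}\Big(p^{3/2}|A|+p\,|A|^{1/2}\big(|A|+p^{1-h}|A|^2\big)^{1/2}\Big)\ll p^{d-\frac12}|A|+p^{\frac{3h-1}{2}}|A|^{3/2},\]
which is the assertion. \qed

\subsection{Sharpness of Theorem \ref{thm:main}}

\begin{proposition}\label{prop:sharp}
Let the form be $x_1^2+\dots+x_d^2$, with $d=2h$. For every integer $T$ with $p^{1/2}\le T\le p/100$, there is a set $A\subset\F_p^d$ with $|A|=p^{h-1}T^2$ and
\[\M(A)\gg p^{\frac{3d}{2}-1}|A|^3\log\frac{p^{h+1}}{|A|}.\]
\end{proposition}
\begin{proof}
Let $U$ be totally isotropic of dimension $h-1$. Comparing discriminants, we find orthogonal vectors $e_1,e_2\in U^\perp$ with $\|e_1\|=1$ and $\|e_2\|=(-1)^{h-1}$. Put
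\[A=U+\{ie_1+i'e_2\colon1\le i,i'\le T\},\qquad H=\lfloor p/(20T)\rfloor.\]
Let $\xi\in U+ae_1+be_2$ with $1\le a,b\le H$. For $x\in A$, the product $\xi\cdot x$ is represented by an integer of modulus at most $p/10$. Hence $|\widehat A(\xi)|\ge|A|/2$. Also $\|\xi\|=a^2\pm b^2$, with sign $(-1)^{h-1}$, and this integer has modulus less than $p$.

For either sign, it is classical that the equation $a^2\pm b^2=a'^2\pm b'^2\ne0$ has $\gg H^2\log H$ solutions in $\{1,\dots,H\}$. Therefore $\M(A)\gg p^{2h-2}|A|^4H^2\log H$. Since $H^2\sim p^{h+1}/|A|$, the proposition follows.
\end{proof}

\section{Distances and character sums}

\subsection{Proof of Theorem \ref{thm:dist} and Corollary \ref{cor:char}}
When $|A|,|B|\ge p^h$, the second term in Theorem \ref{thm:main} dominates. Lemma \ref{lem:fourier}(1) then gives
\begin{equation}\label{eq:var}
\Var(\nu_{A,B})\lesssim p^{h-1}(|A||B|)^{3/2}.
\end{equation}

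\begin{proof}[Proof of Theorem \ref{thm:dist}]
The mean of $\nu_{A,B}$ on $\F_p^*$ is $(|A||B|-\nu_{A,B}(0))/(p-1)$. By Lemma \ref{lem:fourier}(2), it differs from $|A||B|/p$ by $O(p^{h-1}(|A||B|)^{1/2})$. Centring at $|A||B|/p$ therefore adds $O(p^{d-1}|A||B|)$ to the left side of \eqref{eq:var}, and this is absorbed by the right side. Each missing nonzero distance contributes $(|A||B|/p)^2$ to the sum, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
Take the form $x_1x_2$ on $\F_p^2$, with $A=X\times X$ and $B=(-Y)\times(-Y)$. Then
\[\sum_{t\ne0}\nu_{A,B}(t)\psi(t)=\Big(\sum_{x\in X}\sum_{y\in Y}\psi(x+y)\Big)^2.\]
By Plancherel's theorem on $\F_p^*$, the fourth moment equals $(p-1)\Var(\nu_{A,B})$. Now apply \eqref{eq:var}.
\end{proof}

\subsection{Sharpness of Theorem \ref{thm:dist}}
Lemma \ref{lem:fourier}(1) and the identity $\sum_r\sigma_A(r)=p^d|A|$ give
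\[\Var(\nu_{A,A})\ge p^{-d}\Big(\M(A)-\frac{p^{2d}|A|^2}{p-1}\Big).\]
For the sets of Proposition \ref{prop:sharp}, the subtracted term is at most $\M(A)/2$ once $|A|$ exceeds a large constant multiple of $p^h$. For these sets, the sum in Theorem \ref{thm:dist} is $\gg p^{h-1}|A|^3$.

\section{Intersection patterns}

\subsection{Proof of Theorem \ref{thm:int}}
By Lemma \ref{lem:fourier}(3) and the bound $\sigma_A(0)\le p^d|A|$,
\[\sigma_A(0)^2\le p^{2d-1}|A|^2+p^{3h-1}|A|^3.\]
So Theorem \ref{thm:main} gives $\sum_{r\in\F_p}\sigma_A(r)^2\lesssim p^{3h-1}|A|^3$, and likewise for $B$.

The orbit of a nonzero vector $\xi$ under $O(d)$ is the set of nonzero vectors on its sphere, and it has $\sim p^{d-1}$ elements. By Plancherel's theorem,
\begin{align*}
\frac1{|O(d)|}\sum_{g,z}\big(|A\cap(gB+z)|-\mu\big)^2&=\frac{p^{-d}}{|O(d)|}\sum_g\sum_{\xi\ne0}|\widehat A(\xi)|^2|\widehat B(g^{-1}\xi)|^2\\
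&\ll p^{1-2d}\sum_{r\in\F_p}\sigma_A(r)\sigma_B(r)\lesssim p^{-h}(|A||B|)^{3/2}=p^d\mu^{3/2}.
\end{align*}
This proves (1).

Since $I(P,R)-\mu|R|=\sum_{(g,z)\in R}(|A\cap(gB+z)|-\mu)$, part (2) follows from the Cauchy--Schwarz inequality and $|O(d)|\sim p^{d(d-1)/2}$.

Each $g$ for which the conclusion of (3) fails contributes at least $\varepsilon^3\mu^2p^d$ to the double sum in (1). This proves (3). \qed

\subsection{Sharpness of Theorem \ref{thm:int}}
For $A=B$, the computation above shows that the left side of (1) is $\gg p^{1-3d}\M(A)$. For the sets of Proposition \ref{prop:sharp}, this is $\gg\mu^{3/2}$.

The same sets show that (2) and (3) are sharp in the plane. Let $p\equiv3\bmod4$, let $A=B=\{1,\dots,T\}^2$, and let $H$ be as in that proposition. For each primitive vector $\xi\in\{1,\dots,H\}^2$, let $g$ be the reflection that fixes $\xi$. These reflections are distinct because $H^2<p$, so there are $\sim p^2/|A|$ of them.

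For $x,y\in A$, the product $\xi\cdot(x-gy)=\xi\cdot(x-y)$ is represented by an integer of modulus at most $p/10$. Hence $A\cap(gA+z)$ is empty for at least half of all $z$. For $\varepsilon<1/2$, this forces $|E|\gg p^2/|A|$ in (3). If $R$ is the set of these motions with empty intersection, then $|R|\sim p^4/|A|$ and $I(P,R)=0$. Both sides of (2) then have order $p^2|A|$.

\begin{thebibliography}{99}

\bibitem{ACZ} A. Ayyad, T. Cochrane, and Z. Zheng, \emph{The congruence $x_1x_2\equiv x_3x_4\pmod p$, the equation $x_1x_2=x_3x_4$, and mean values of character sums}, J. Number Theory \textbf{59} (1996), 398--413.

\bibitem{BIP} M. Bennett, A. Iosevich, and J. Pakianathan, \emph{Three-point configurations determined by subsets of $\mathbb{F}_q^2$ via the Elekes--Sharir paradigm}, Combinatorica \textbf{34} (2014), 689--706.

\bibitem{CEHIK} J. Chapman, M. B. Erdo\u{g}an, D. Hart, A. Iosevich, and D. Koh, \emph{Pinned distance sets, $k$-simplices, Wolff's exponent in finite fields and sum-product estimates}, Math. Z. \textbf{271} (2012), 63--93.

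\bibitem{Dvir} Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009), 1093--1097.

\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf, and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013), 2305--2328.

\bibitem{ES} G. Elekes and M. Sharir, \emph{Incidences in three dimensions and distinct distances in the plane}, Combin. Probab. Comput. \textbf{20} (2011), 571--608.

\bibitem{EOT} J. S. Ellenberg, R. Oberlin, and T. Tao, \emph{The Kakeya set and maximal conjectures for algebraic varieties over finite fields}, Mathematika \textbf{56} (2010), 1--25.

\bibitem{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. \textbf{181} (2015), 155--190.

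\bibitem{HIKR} D. Hart, A. Iosevich, D. Koh, and M. Rudnev, \emph{Averages over hyperplanes, sum-product theory in vector spaces over finite fields and the Erd\H{o}s--Falconer distance conjecture}, Trans. Amer. Math. Soc. \textbf{363} (2011), 3255--3275.

\bibitem{IKLPS} A. Iosevich, D. Koh, S. Lee, T. Pham, and C.-Y. Shen, \emph{On restriction estimates for the zero radius sphere over finite fields}, Canad. J. Math. \textbf{73} (2021), 769--786.

\bibitem{IR} A. Iosevich and M. Rudnev, \emph{Erd\H{o}s distance problem in vector spaces over finite fields}, Trans. Amer. Math. Soc. \textbf{359} (2007), 6127--6142.

\bibitem{KS} D. Koh and H.-S. Sun, \emph{Distance sets of two subsets of vector spaces over finite fields}, Proc. Amer. Math. Soc. \textbf{143} (2015), 1679--1692.

\bibitem{Lewko} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{Mat} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets}, Mathematika \textbf{34} (1987), 207--228.

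\bibitem{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{MPPRS} B. Murphy, G. Petridis, T. Pham, M. Rudnev, and S. Stevens, \emph{On the pinned distances problem in positive characteristic}, J. London Math. Soc. \textbf{105} (2022), 469--499.

\bibitem{PSTX} T. Pham, C.-Y. Shen, D. T. Tran, and B. Xue, \emph{Distance conjectures via incidence theorems}, arXiv:2610.01795. Our remarks on its method refer to the version titled \emph{Quadratic distances in even dimensions over prime fields}.

\bibitem{PSX} T. Pham, C.-Y. Shen, and B. Xue, \emph{On Erd\H{o}s--Falconer distance problem in even dimensions}, arXiv:2607.17324.

\bibitem{PY} T. Pham and S. Yoo, \emph{Intersection patterns and connections to distance problems}, arXiv:2304.08004.

\bibitem{Phi} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

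\bibitem{SS} S. Saraf and M. Sudan, \emph{An improved lower bound on the size of Kakeya sets over finite fields}, Anal. PDE \textbf{1} (2008), 375--379.

\end{thebibliography}

\end{document}
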